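\documentclass[12pt]{amsart}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\av}[2]{\langle #1\rangle_{#2}}
\newcommand{\Hess}{\operatorname{Hess}}
\begin{document}
\title[From forms to lower bounds]{Heat kernels on forms and lower bounds on functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a doubling manifold with a Gaussian upper bound for the heat kernel, we prove that the Gaussian lower bound holds if and only if gradients of harmonic functions satisfy a reverse H\"older inequality with some exponent $p>2$. We show that the lower bound also follows from a form bound on the negative part of the Ricci curvature, with any constant below $(n-1)/(n-2)$, and we deduce estimates for the heat kernel on one-forms. When doubling and the Gaussian bound are replaced by the Euclidean Sobolev inequality, and $n\ge4$, we obtain the on-diagonal lower bound for any constant below $4/(n-1)$. Both thresholds are optimal.
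\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The purpose of this paper is to show that very weak information on one-forms turns an upper bound for the heat kernel on functions into a two-sided bound.

A Gaussian estimate for the heat kernel on one-forms is a strong property. Together with the same estimate on functions, it gives a pointwise gradient bound, and hence the lower bound of Li and Yau \cite{LY,CD2}. It has been obtained when the negative part of the Ricci curvature is small in a Kato sense, at least near infinity \cite{CZ,De,CDS}. Coulhon and Zhang \cite{CZ} also considered a much weaker $L^2$ condition, strong positivity, under which they proved the Gaussian estimate on forms up to a power of time. This loss destroys the pointwise gradient bound, and the classical argument for the lower bound no longer applies.

Throughout, $M$ is a complete, connected, non-compact Riemannian manifold of dimension $n\ge3$, with distance $d$ and measure $\mu$. Integrals are taken with respect to $\mu$ unless stated otherwise. We write $|E|=\mu(E)$, and $\av fE$ for the mean of $f$ on $E$. If $B=B(x,r)$, then $\lambda B=B(x,\lambda r)$. The non-negative Laplacian on functions is $\Delta$, with semigroup $P_t$ and kernel $p_t$. The corresponding objects on one-forms are $\vec\Delta$, $\vec P_t$ and $\vec p_t$.

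Our question is the following.

\medskip
{\it Given an upper bound for the heat kernel on functions, how much must be known on one-forms in order to obtain the matching lower bound?}
\medskip

Something must be known, since the connected sum of two copies of $\mathbb R^n$ satisfies the Gaussian upper bound but not the lower one \cite{BCF}. We shall mostly work under the first two assumptions of \cite{CZ}.

\medskip
{\it Assumption (A). One has $|2B|\le C|B|$ for all balls $B$.}

\medskip
{\it Assumption (B). One has $p_t(x,y)\le C|B(x,\sqrt t)|^{-1}e^{-cd^2(x,y)/t}$ for all $x,y\in M$ and $t>0$.}
\medskip

The estimate we are aiming at is
\[
\frac{c}{|B(x,\sqrt t)|}e^{-Cd^2(x,y)/t}\le p_t(x,y)\le\frac{C}{|B(x,\sqrt t)|}e^{-cd^2(x,y)/t}.\tag{LY}
\]
By the theorem of Grigor'yan and Saloff-Coste (see \cite[Chapter 5]{SC}), (LY) is equivalent to the parabolic Harnack inequality. It is also equivalent to (A) together with the Poincar\'e inequality
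\[
\inf_{m\in\mathbb R}\int_B|f-m|^2\le Cr^2\int_{\lambda B}|\nabla f|^2\tag{P}
\]
for all balls $B$ of radius $r$, where $\lambda\ge1$ is any fixed number.

Assumptions (A) and (B) amount to a relative Faber--Krahn inequality \cite{G}. We shall use them through the following standard consequences, see \cite{G,SC}. There is $\nu>2$ such that $|\lambda B|\le C\lambda^\nu|B|$ for $\lambda\ge1$ and, with $\kappa=\nu/(\nu-2)$,
\begin{equation}\label{sob}
\av{|f|^{2\kappa}}B^{1/\kappa}\le Cr^2\av{|\nabla f|^2}B,\qquad f\in W_0^{1,2}(B).
\end{equation}
Non-negative harmonic functions on $B$ satisfy
\begin{equation}\label{mv}
\sup_{\frac12B}u\le C\av uB.
\end{equation}
Finally, by \eqref{sob} the Dirichlet heat kernel of $B$ has mass at most $\min(1,C(r^2/t)^{\nu/2})$. Hence the Dirichlet Green operator $G_B$ satisfies
\begin{equation}\label{green}
\|G_Bf\|_{L^1(B)}\le Cr^2\|f\|_{L^1(B)}.
\end{equation}

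Let us turn to curvature. Denote by $V\ge0$ the negative part of the lowest eigenvalue of the Ricci tensor, and consider the condition
\[
\int_MVf^2\le\alpha\int_M|\nabla f|^2,\qquad f\in C_0^\infty(M).\tag{SP$_\alpha$}
\]
Strong positivity in the sense of \cite{CZ} means that this holds for some $\alpha<1$. In that case let $p^V_t$ be the heat kernel of $\Delta-V$. One has the domination property
\begin{equation}\label{dom}
|\vec p_t(x,y)|\le p^V_t(x,y)
\end{equation}
(see \cite{HSU}, applied on an exhaustion if $V$ is unbounded). We shall also allow $\alpha\ge1$, and we set
\[
\beta=\frac{n-2}{n-1}.
\]

Here is a summary of the results. In Section \ref{low} we prove that, under (A) and (B), the estimate (LY) is equivalent to a reverse H\"older inequality for gradients of harmonic functions, with an exponent $p>2$ that may be arbitrarily close to $2$. We also prove that (LY) follows from (SP$_\alpha$) whenever $\alpha<1/\beta$, and that this threshold is optimal. In particular, every manifold covered by the main theorem of \cite{CZ} satisfies the parabolic Harnack inequality. In Section \ref{forms} we return to forms. Any $L^2$ to $L^p$ decay of $\vec P_t$ at the natural rate implies (LY), and strong positivity gives matching upper and lower bounds for $p_t^V$. In Section \ref{wd} we drop the doubling condition and assume instead that $p_t\le Ct^{-n/2}$. The optimal threshold then becomes $4/(n-1)$.

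\section{Lower bounds for the heat kernel and strong positivity}\label{low}

This section is devoted to the following two theorems.

\begin{theorem}\label{main}
Suppose that $M$ satisfies (A), (B), and {\rm(SP$_\alpha$)} for some $\alpha<\frac{n-1}{n-2}$. Then {\rm(LY)} holds.
\end{theorem}

\begin{theorem}\label{meyers}
Suppose that $M$ satisfies (A) and (B). Then {\rm(LY)} holds if and only if there are $p>2$ and $C$ such that
\[
\av{|\nabla u|^p}B^{1/p}\le C\av{|\nabla u|^2}{2B}^{1/2}\tag{RH$_p$}
\]
for every ball $B$ and every harmonic function $u$ on $2B$.
\end{theorem}

The constants in (LY) depend only on those in the hypotheses.

\medskip
{\it Remark.} Theorem \ref{main} fails for $\alpha=\frac{n-1}{n-2}$. Take $\mathbb R\times S^{n-1}$ with the metric $ds^2+\phi^2g_{S^{n-1}}$, where $\phi=\sqrt{1+s^2}$. It is quasi-isometric to the connected sum of two copies of $\mathbb R^n$, so (A) and (B) hold. The Ricci eigenvalues are $-(n-1)\phi^{-4}$ and $(n-3)\phi^{-4}$, so $V=(n-1)\phi^{-4}$. The positive function $\phi^{2-n}$ is annihilated by $\Delta-\beta V$, which gives (SP$_{1/\beta}$). But $\int_0^s\phi^{1-n}$ is a non-constant bounded harmonic function, so (LY) fails.
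\medskip

Let us compare these statements with earlier work. That (LY) implies (RH$_p$) for some $p>2$ is a version of Meyers' theorem, proved on manifolds by Auscher and Coulhon \cite{AC}. The new part of Theorem \ref{meyers} is the converse. Lower bounds have been deduced from gradient estimates in \cite{Co,BeCF,CJKS}. There the exponent is infinite or larger than the doubling exponent, or else some Poincar\'e inequality is assumed. Reverse H\"older inequalities were used as a substitute for (P) in \cite{BF}.

On the curvature side, (LY) is obtained in \cite{Ca,CMT} without assuming (A) and (B). Those papers require a Kato condition, or a solution of $\Delta h=\lambda Vh$, with $\lambda>n-2$, that is bounded above and below. No such control follows from (SP$_\alpha$). The constant $\frac{n-1}{n-2}$ comes from Yau's refined Kato inequality. It appears in the theorems of Li and Wang on the number of ends \cite{LW}.

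The plan of the proof is as follows. For a function $u$ with values in $[0,1]$, put
\[
\hat u=\min(u,1-u).
\]
Both theorems are reduced to the following non-concentration property: there are $C,\theta>0$ such that, for every ball $B$ of radius $r$ and every harmonic $u:8B\to[0,1]$,
\[
r^2\av{|\nabla u|^2\,1_{\{1/4<u<3/4\}}}B\le C\av{\hat u}{8B}^{1+\theta}.\tag{N}
\]
In Section \ref{dich} we show that, under (N), a harmonic function cannot be close to $0$ on one part of a ball and close to $1$ on the rest. The method is an iteration in the manner of De Giorgi, but the function changes at each step: it is made steeper, and then made harmonic again. Section \ref{poin} deduces (P). Sections \ref{grad} and \ref{end} verify (N).

\subsection{A dichotomy for harmonic functions}\label{dich}

\begin{proposition}\label{eps}
Assume (A), (B) and {\rm(N)}. There is $\eta\in(0,1)$ with the following property. If $u:B\to[0,1]$ is harmonic and $\av{\hat u}B\le\eta$, then either $u\le1/4$ on $\frac14B$, or $u\ge3/4$ on $\frac14B$.
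\end{proposition}

\begin{proof}
We rescale the metric and normalize the measure so that $B$ has radius $1$ and $|B|=1$. Let $B_k$ and $B_k'$ be the concentric balls of radii $\frac12+2^{-k-1}$ and $\frac12+3\cdot2^{-k-3}$. Thus $B_0=B$ and $\frac12B\subset B_{k+1}\subset B_k'\subset B_k$. Fix a smooth $\varphi:[0,1]\to[0,1]$ equal to $0$ on $[0,\frac25]$ and to $1$ on $[\frac35,1]$.

Starting from $u_0=u$, define harmonic functions $u_k:B_k\to[0,1]$ by
\[
f_k=\varphi(u_k),\qquad u_{k+1}=f_k-G_{B_{k+1}}(\Delta f_k).
\]
So $u_{k+1}$ is the harmonic function on $B_{k+1}$ with the boundary values of $f_k$. It takes values in $[0,1]$ by the weak maximum principle. Put
\[
z_k=\int_{B_k}\hat u_k,\qquad X_k=B_k'\cap\{\tfrac14<u_k<\tfrac34\},\qquad E_k=\int_{X_k}|\nabla u_k|^2.
\]
Then $z_k\le1$ and $|X_k|\le4z_k$.

\medskip
{\it Step 1.} Cover $B'_k$ by balls $b_i$ of radius $\rho=2^{-k-6}$, centred in $B_k'$, such that the balls $8b_i\subset B_k$ have bounded overlap. Since $|b_i|\ge c\rho^\nu$, property (N) gives
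\begin{equation}\label{Ek}
E_k\le C\rho^{-2}\sum_i\av{\hat u_k}{8b_i}^{\theta}\int_{8b_i}\hat u_k\le C\rho^{-2-\nu\theta}z_k^{1+\theta}\le C^{k+1}z_k^{1+\theta}.
\end{equation}

Next let $Y_k=B_{k+1}\cap\{\frac25<u_k<\frac35\}$. Take a smooth $\psi$ supported in $(\frac14,\frac34)$ and equal to $1$ on $[\frac25,\frac35]$. Take a cut-off function $\chi$ supported in $B_k'$, equal to $1$ on $B_{k+1}$, with $|\nabla\chi|\le C2^k$. Applying \eqref{sob} to $\chi\psi(u_k)$, we get
\begin{equation}\label{Yk}
|Y_k|\le C\left(E_k+4^k|X_k|\right)^\kappa\le C^{k+1}z_k^\kappa.
\end{equation}

\medskip
{\it Step 2.} Since $\Delta f_k=-\varphi''(u_k)|\nabla u_k|^2$, estimate \eqref{green} yields
\begin{equation}\label{move}
\|u_{k+1}-f_k\|_{L^1(B_{k+1})}\le CE_k.
\end{equation}
On $B_{k+1}$ the function $\hat f_k$ vanishes outside $Y_k$. Therefore, with $\gamma=\min(\theta,\kappa-1)$ and some $C_0\ge2^\gamma$,
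\[
z_{k+1}\le|Y_k|+CE_k\le C_0^{k+1}z_k^{1+\gamma}.
\]
Let $b=C_0^{1/\gamma}\ge2$, and take $\eta$ so small that $C_0\eta^\gamma\le1/b$. By induction, $z_k\le b^{-k}z_0$ and $|Y_k|+CE_k\le z_k/b$ for all $k$.

\medskip
{\it Step 3.} One has $|f_k-u_k|\le C\hat u_k$. Together with \eqref{move}, this gives
\[
\|u_{k+1}-u_k\|_{L^1(\frac12B)}\le Cz_k\le C2^{-k}\eta.
\]
Thus $u_k$ converges in $L^1(\frac12B)$ to a function $u_\infty$ with $\|u-u_\infty\|_{L^1(\frac12B)}\le C\eta$. This limit is harmonic. Since $z_k\to0$, it takes only the values $0$ and $1$. The ball $\frac12B$ is connected, so $u_\infty\equiv0$ or $u_\infty\equiv1$.

By \eqref{mv}, applied to $u$ or to $1-u$, we get $|u-u_\infty|\le C\eta$ on $\frac14B$. It remains to decrease $\eta$ so that $C\eta\le1/4$.
\end{proof}

\subsection{The Poincar\'e inequality}\label{poin}

\begin{proposition}\label{NP}
Assume (A), (B) and {\rm(N)}. Then {\rm(P)} holds, and hence so does {\rm(LY)}.
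\end{proposition}

\begin{proof}
Normalize $B$ as above and put $B'=\frac14B$. We first claim that, for every Lipschitz function $f$ on $B$,
\begin{equation}\label{cap}
\min\left(|B'\cap\{f\le0\}|,\ |B'\cap\{f\ge1\}|\right)\le C\int_B|\nabla f|^2.
\end{equation}
Fix an integer $N\ge2/\eta$. For some $j\in\{0,\dots,N-1\}$, the set $B\cap\{j<Nf<j+1\}$ has measure at most $1/N$. Let $g=\min((Nf-j)_+,1)$, and let $u:B\to[0,1]$ be harmonic with $u-g\in W^{1,2}_0(B)$. By \eqref{sob},
\[
e:=\int_B|u-g|^2\le C\int_B|\nabla g|^2\le CN^2\int_B|\nabla f|^2.
\]
If $e\ge\eta^2/4$, then \eqref{cap} is trivial. Otherwise $\int_B\hat u\le1/N+\sqrt e\le\eta$, and Proposition \ref{eps} applies. If $u\le1/4$ on $B'$, then $|u-g|\ge3/4$ on $B'\cap\{f\ge1\}$, so this set has measure at most $2e$. If $u\ge3/4$ on $B'$, the same holds for $B'\cap\{f\le0\}$. This proves \eqref{cap}.

We conclude by Maz'ya's truncation argument. Subtract a constant so that $0$ is a median of $f$ on $B'$. For $k\in\mathbb Z$, apply \eqref{cap} to $\min((2^{-k}f-1)_+,1)$. The first set in \eqref{cap} then fills at least half of $B'$, so
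\[
4^k|B'\cap\{f\ge2^{k+1}\}|\le C\int_{B\cap\{2^k<f<2^{k+1}\}}|\nabla f|^2.
\]
Summing over $k$ gives $\int_{B'}f_+^2\le C\int_B|\nabla f|^2$. The same applies to $-f$, and (P) follows with $\lambda=4$.
\end{proof}

\subsection{Gradient estimates}\label{grad}

The first lemma says that (N) is nearly true with $\theta=0$, with no assumption on curvature.

\begin{lemma}\label{L1}
Assume (A), and let $0<\varepsilon<1$. If $B$ has radius $r$ and $u:2B\to[0,1]$ is harmonic, then
\[
r\av{|\nabla u|}B+r^2\av{|\nabla u|^2}B\le C_\varepsilon\av{\hat u}{2B}^{1-\varepsilon}.
\]
\end{lemma}

\begin{proof}
We may assume that $0<u<1$. Put $w=u(1-u)\le\hat u$, and let $F(u)=w^{1-\varepsilon}$. Then $|F'(u)|\le w^{-\varepsilon}$ and $-F''(u)\ge c_\varepsilon w^{-1-\varepsilon}$. Let $\chi$ be a cut-off function between $B$ and $2B$. Testing $\Delta u=0$ against $\chi^2F'(u)$ and using the Cauchy--Schwarz inequality, we find
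\[
\int\chi^2w^{-1-\varepsilon}|\nabla u|^2\le C\int w^{1-\varepsilon}|\nabla\chi|^2\le Cr^{-2}|B|\av{\hat u}{2B}^{1-\varepsilon}.
\]
Since $w\le1$, this bounds the second term. For the first one, write
\[
\av{|\nabla u|}B^2\le\av{w^{-1-\varepsilon}|\nabla u|^2}B\av{w^{1+\varepsilon}}B
\]
and use $w^{1+\varepsilon}\le\hat u$.
\end{proof}

Curvature enters through the next lemma, which is a standard use of Bochner's formula (compare \cite{LW}).

\begin{lemma}\label{boch}
Assume {\rm(SP$_\alpha$)} with $\alpha\beta<1$. Let $u$ be harmonic on an open set $\Omega$, and let $a\ge\beta$ satisfy
\begin{equation}\label{a}
\alpha a^2<2a-\beta.
\end{equation}
Then $v=|\nabla u|^a$ belongs to $W^{1,2}_{loc}(\Omega)$, and
\begin{equation}\label{cacc}
\int|\nabla(\chi v)|^2\le C\int v^2|\nabla\chi|^2
\end{equation}
for all Lipschitz $\chi$ with compact support in $\Omega$. Moreover $(\Delta-\beta V)|\nabla u|^\beta\le0$ weakly.
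\end{lemma}

\begin{proof}
Let $\omega=(|\nabla u|^2+\varepsilon)^{1/2}$. Since $\Hess u$ is trace-free, $|\nabla\omega|^2\le\frac{n-1}n|\Hess u|^2$. Bochner's formula then gives $\Delta\omega\le V\omega-(1-\beta)|\nabla\omega|^2/\omega$. Hence $v_\varepsilon=\omega^a$ satisfies
\begin{equation}\label{sub}
\Delta v_\varepsilon\le aVv_\varepsilon-(1-\beta/a)|\nabla v_\varepsilon|^2/v_\varepsilon.
\end{equation}
Multiply by $\chi^2v_\varepsilon$, integrate, and use (SP$_\alpha$):
\[
(2-\beta/a)\int\chi^2|\nabla v_\varepsilon|^2+2\int\chi v_\varepsilon\nabla\chi\cdot\nabla v_\varepsilon\le a\alpha\int|\nabla(\chi v_\varepsilon)|^2.
\]
As $a\alpha<2-\beta/a$, Young's inequality gives \eqref{cacc} for $v_\varepsilon$, uniformly in $\varepsilon$. Let $\varepsilon\to0$. The exponent $a=\beta$ satisfies \eqref{a}, and the last assertion is the limit of \eqref{sub} in that case.
\end{proof}

\begin{lemma}\label{rh}
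Assume (A) and (B). Let $v\ge0$ be locally bounded and satisfy \eqref{cacc} in $2B$. Then, for $0<s<2$,
\[
\av{v^{2\kappa}}B^{1/(2\kappa)}\le C\av{v^s}{2B}^{1/s}.
\]
\end{lemma}

\begin{proof}
Define $\tau\in(0,1)$ by $\frac12=\frac{1-\tau}{2\kappa}+\frac\tau s$, and put $m=1/\tau$. Let $\chi$ be a cut-off function between $B$ and $2B$. With norms taken for the normalized measure on $2B$, inequalities \eqref{sob}, \eqref{cacc} and H\"older's inequality give
\[
\|\chi^mv\|_{2\kappa}\le C\|\chi^{m-1}v\|_2\le C\|\chi^mv\|_{2\kappa}^{1-\tau}\|v\|_s^\tau.\qedhere
\]
\end{proof}

\subsection{Proof of Theorems \ref{main} and \ref{meyers}}\label{end}

By Proposition \ref{NP} and \cite{AC}, it is enough to verify (N) in each case. Let $u:8B\to[0,1]$ be harmonic. Put $D=r|\nabla u|$ and $z=\av{\hat u}{8B}$.

Assume first (RH$_p$). The set $B\cap\{\frac14<u<\frac34\}$ has measure at most $Cz|B|$. By H\"older's inequality and Lemma \ref{L1}, the left-hand side of (N) is at most
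\[
C\av{D^p}B^{2/p}z^{1-2/p}\le C\av{D^2}{2B}\,z^{1-2/p}\le Cz^{2-2/p-\varepsilon}.
\]
The exponent exceeds $1$ for small $\varepsilon$. This proves Theorem \ref{meyers}.

Assume now (SP$_\alpha$) with $\alpha\beta<1$. Let $a>\beta$ satisfy \eqref{a}, and let $v=|\nabla u|^a$. Since $a>\beta\ge\frac12$, Lemma \ref{rh} applies with $s=1/a$. It gives
\begin{equation}\label{g1}
\av{D^{2a}}{2B}\le\av{D^{2\kappa a}}{2B}^{1/\kappa}\le C\av D{4B}^{2a}.
\end{equation}
Next, test $\Delta u=0$ against $u\chi^2v^2$. As $|u|\le1$, we obtain $\int\chi^2v^2|\nabla u|^2\le4\int|\nabla(\chi v)|^2$. By \eqref{cacc} and \eqref{g1},
\begin{equation}\label{g2}
\av{D^{2+2a}}B\le C\av{D^{2a}}{2B}\le C\av D{4B}^{2a}.
\end{equation}
Condition \eqref{a} holds for $a=\beta$, so we may choose $a\in(\beta,1)$. Then $D^2\le D^{2a}+D^{2+2a}$, and Lemma \ref{L1} yields
\[
\av{D^2}B\le C\av D{4B}^{2a}\le Cz^{2a(1-\varepsilon)}.
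\]
Since $2a>1$, this is (N) for small $\varepsilon$. Theorem \ref{main} is proved.\qed

\section{Bounds for the heat kernel on forms and the Riesz transform}\label{forms}

We begin with the question of the introduction, in terms of the semigroup on forms. The classical argument needs the case $p=\infty$ of the estimate below. In fact any $p>2$ will do.

\begin{theorem}\label{decay}
Suppose that $M$ satisfies (A) and (B) and that, for some $p>2$,
\[
\big\|\,|B(\cdot,\sqrt t)|^{\frac12-\frac1p}\vec P_t\omega\big\|_p\le C\|\omega\|_2
\]
for all $t>0$ and all square integrable one-forms $\omega$. Then {\rm(LY)} holds.
\end{theorem}

\begin{proof}
Let $B$ have radius $r$ and let $u$ be harmonic on $2B$. Put $\omega=\chi\,du$, where $\chi\in C_0^\infty(2B)$, $0\le\chi\le1$, and $\chi=1$ near $\frac32B$. Let $\Phi$ be an even Schwartz function with $\Phi(0)=1$ and Fourier transform supported in $[-\frac12,\frac12]$. Since $\vec\Delta\omega=0$ on $\frac32B$, finite propagation speed gives $\Phi(r\vec\Delta^{1/2})\omega=du$ on $B$.

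Fix $m>\nu/4$. By the spectral theorem,
\[
\Phi(r\vec\Delta^{1/2})\omega=(1+r^2\vec\Delta)^{-m}\omega'=\frac1{\Gamma(m)}\int_0^\infty e^{-s}s^{m-1}\vec P_{sr^2}\omega'\,ds,
\]
with $\|\omega'\|_2\le C\|\omega\|_2$. For $x\in B$ one has $|B(x,r\sqrt s)|\ge c\min(1,s)^{\nu/2}|B|$. Hence $\|du\|_{L^p(B)}\le C|B|^{\frac1p-\frac12}\|du\|_{L^2(2B)}$, and Theorem \ref{meyers} applies.
\end{proof}

With the lower bound at hand, one can determine $p_t^V$ completely under strong positivity. Recall that, since $\Delta-V\ge0$, the equation $\Delta h=Vh$ has a positive solution on $M$ \cite{FS}.

\begin{theorem}\label{ground}
Suppose that $M$ satisfies (A), (B), and {\rm(SP$_\alpha$)} with $\alpha<1$. Let $h>0$ solve $\Delta h=Vh$, and put $w_t(x)=h(x)/\inf_{B(x,\sqrt t)}h$. Then, for all $x,y\in M$ and $t>0$,
\[
c\,\frac{w_t(x)w_t(y)}{|B(x,\sqrt t)|}e^{-Cd^2(x,y)/t}\le p_t^V(x,y)\le C\,\frac{w_t(x)w_t(y)}{|B(x,\sqrt t)|}e^{-cd^2(x,y)/t}.
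\]
In particular the upper bound holds for $|\vec p_t(x,y)|$.
\end{theorem}

{\it Remark.} The main theorem of \cite{CZ} assumes in addition that $V$ is bounded and in some $L^p$, and that unit balls do not collapse. It has a power of $t$ in place of $w_t(x)w_t(y)$. Since the estimate above is two-sided, nothing better can be obtained from \eqref{dom}, apart from the constants.

\begin{proof}
We use the classical Doob transform. The function $h$ is superharmonic, so $h\ge P_{r^2}h$. By Theorem \ref{main}, $\av h{2B}\le C\inf_Bh$ for every ball $B$ of radius $r$. Next,
\[
\int|\nabla(\chi h)|^2=\int V\chi^2h^2+\int h^2|\nabla\chi|^2,
\]
so $h$ satisfies \eqref{cacc}. Lemma \ref{rh} with $s=1$ gives
\begin{equation}\label{A1}
\av{h^2}B\le C\inf_Bh^2.
\end{equation}
In particular $h^2\mu$ is doubling.

Let $x\in B$ and $r_j=2^{1-j}r$. By (P), a telescoping sum and the Cauchy--Schwarz inequality,
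\[
|f(x)-\av fB|^2\le Cr^2\sum_{j\ge0}2^{-j}\av{|\nabla f|^2}{B(x,r_j)}.
\]
Integrate over $B$ against $h^2\mu$. By Fubini's theorem, (A) and \eqref{A1},
\[
\int_B|f-\av fB|^2h^2\le Cr^2\sum_{j\ge0}2^{-j}\int_{3B}|\nabla f(y)|^2\av{h^2}{B(y,r_j)}\,d\mu(y)\le Cr^2\int_{3B}|\nabla f|^2h^2.
\]
Thus the weighted manifold $(M,h^2\mu)$ satisfies (A) and (P), hence (LY) \cite{SC,St}. Its heat kernel is $p_t^V(x,y)/h(x)h(y)$. By \eqref{A1}, the weighted measure of a ball $B$ is comparable to $|B|\inf_Bh^2$. Writing (LY) symmetrically in $x$ and $y$ gives the result.
\end{proof}

For $\alpha<1$, the Riesz transform is known to be bounded for some exponents $p>2$ \cite{CMO}. Theorem \ref{main} extends this to the whole range $\alpha<1/\beta$.

\begin{corollary}
Under the assumptions of Theorem \ref{main}, with $\alpha>0$, let $a_+=(1+\sqrt{1-\alpha\beta})/\alpha$. Then $\nabla\Delta^{-1/2}$ is bounded on $L^p$ for $1<p<\max(2+2a_+,2\kappa a_+)$.
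\end{corollary}

\begin{proof}
The case $p\le2$ is in \cite{CD1}. For $p>2$, it is proved in \cite{CJKS} that, under (A) and (P), boundedness is equivalent to the estimate $r\av{|\nabla u|^p}B^{1/p}\le C\av{|u|}{2B}$ for harmonic $u$. Condition \eqref{a} holds for $\beta<a<a_+$. The estimate therefore follows from \eqref{g1}, \eqref{g2}, Lemma \ref{L1}, the mean value inequality and a covering argument.
\end{proof}

\section{Lower bounds on manifolds without doubling condition}\label{wd}

In this last section we make no assumption on the volume of balls. We suppose instead that
\[
\|f\|_{2n/(n-2)}\le C\|\nabla f\|_2,\qquad f\in C_0^\infty(M).\tag{S}
\]
This is equivalent to the uniform bound $p_t(x,y)\le Ct^{-n/2}$. Recall that $M$ is called conformally parabolic if there are compactly supported Lipschitz functions $\chi_j$ such that $\chi_j\to1$ locally uniformly and $\|\nabla\chi_j\|_n\to0$.

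\begin{theorem}\label{final}
Let $n\ge4$. Suppose that $M$ satisfies {\rm(S)}, and {\rm(SP$_\alpha$)} for some $\alpha<\frac4{n-1}$. Then
\[
ct^{-n/2}\le p_t(x,x)\le Ct^{-n/2},\qquad x\in M,\ t>0,
\]
with constants depending only on $n$, $\alpha$ and the constant in {\rm(S)}. Moreover $M$ is conformally parabolic.
\end{theorem}

Hyperbolic space satisfies (S), and (SP$_\alpha$) with $\alpha=\frac4{n-1}$. Both conclusions fail there, so the threshold is optimal.

The same threshold occurs in the splitting theorems of \cite{APX,CMMR}. Carron \cite{Ca} obtained Euclidean estimates from (S) when $\Delta-\lambda V$ has, for some $\lambda>n-2$, a solution bounded above and below. Step 1 below is a variant of the gradient estimates for the Green function due to Colding \cite{Col} and to Cabr\'e, Catino, Mari, Mastrolia and Roncoroni \cite{CCMMR}. We use it in both variables. This will show that the Green function, far from its pole, depends little on the position of the pole.

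\medskip
{\it Remark.} Let $M^n\to\mathbb R^{n+1}$ be a complete two-sided stable minimal immersion, with second fundamental form $II$. Then (S) holds \cite{MS}. The Gauss equation gives $V\le\frac{n-1}n|II|^2$, so stability gives (SP$_\alpha$) with $\alpha=\frac{n-1}n$. For $n=4,5$ this is less than $\frac4{n-1}$. In these dimensions one also has $\int|II|^n|\chi|^n\le C\int|\nabla\chi|^n$ \cite{SSY}, so conformal parabolicity forces $II=0$. Thus Theorem \ref{final} gives another proof of the stable Bernstein theorems of \cite{CLMS,Ma}. It does not cover the case $n=6$, which is settled in \cite{HLW}.

\begin{proof}[Proof of Theorem \ref{final}]
Let $G$ be the minimal Green function of $\Delta$. Fix $o\in M$ and put $g=G(o,\cdot)$. We use the following classical consequences of (S), see \cite{Ca}. The functions $g$ and $p_t(o,\cdot)$ tend to $0$ at infinity, and
\begin{equation}\label{vol}
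|\{g>t\}|\le Ct^{-n/(n-2)}.
\end{equation}
The flux of $g$ through its level sets is $1$, so $\int_{\{s<g<t\}}|\nabla g|^2=t-s$. Hence
\[
dm_t=t^{-1}1_{S_t}|\nabla g|^2d\mu,\qquad S_t=\{t<g<2t\},
\]
is a probability measure. Let $\zeta_t=\min((g/t-1)_+,1)$. Testing $\Delta g=\delta_o$ against $F\zeta_t$, for a locally Lipschitz $F$, gives
\begin{equation}\label{rad}
F(o)-\int F\,dm_t=\int\zeta_t\nabla F\cdot\nabla g.
\end{equation}
The right-hand side vanishes if $F$ is harmonic near $\{g\ge t\}$. Finally, since $G(y,\cdot)$ is superharmonic, Hardy's inequality holds for every $y$:
\begin{equation}\label{hardy}
\int\psi^2|\nabla\log G(y,\cdot)|^2\le4\int|\nabla\psi|^2,\qquad\psi\in C_0^\infty(M).
\end{equation}

\medskip
{\it Step 1. A pointwise bound.} Since $\alpha\beta<1$, the operator $\Delta-\beta V$ has a minimal Green function $K$. It is symmetric and $K\ge G$. We claim that
\begin{equation}\label{GK}
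|\nabla_xG(x,y)|^\beta\le c_nK(x,y).
\end{equation}
Fix $y$ and put $W=|\nabla G(\cdot,y)|^\beta$. At the pole, $W/G(\cdot,y)$ tends to a constant depending only on $n$. Take $c_n$ larger than this constant. Then $w=(W-c_nK(\cdot,y))_+$ vanishes near $y$, and by Lemma \ref{boch} it is a weak subsolution of $\Delta-\beta V$ on $M$.

The function $v=w^{1/\beta}$ is in $L^2$, because $v\le|\nabla G(\cdot,y)|$. Testing against $\chi^2w^{2/\beta-1}$ gives
\[
(2-\beta)\int\chi^2|\nabla v|^2+2\int\chi v\nabla\chi\cdot\nabla v\le\alpha\int|\nabla(\chi v)|^2.
\]
Now $\alpha<\frac4{n-1}\le\frac n{n-1}=2-\beta$, so $\int\chi^2|\nabla v|^2\le C\int v^2|\nabla\chi|^2$. By completeness $v$ is constant, hence zero.

\medskip
{\it Step 2. Decay of $K$.} This is an estimate of Agmon type. The hypothesis $\alpha<4(1-\beta)$ is equivalent to $1-\alpha\beta>(2\beta-1)^2$. So we may choose $\delta>0$ such that $\sigma=\beta-\frac12+\delta$ satisfies $4\sigma^2<1-\alpha\beta$.

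Let $t\le s$ and let $\Omega$ be a smooth bounded domain. Let $v\in W_0^{1,2}(\Omega)$ solve $(\Delta-\beta V)v=m_t$. Put $e=\min(g,2s)^\sigma$ and $\psi=ev$. Then
\[
\int\left(|\nabla\psi|^2-\beta V\psi^2\right)=\int v^2|\nabla e|^2+\int e\psi\,dm_t.
\]
By \eqref{hardy}, $\int v^2|\nabla e|^2\le4\sigma^2\|\nabla\psi\|_2^2$, and $\int\psi\,dm_\tau\le4\sqrt\tau\,\|\nabla\psi\|_2$ for every $\tau>0$. Hence $\|\nabla\psi\|_2\le Ct^{\sigma+1/2}$, and
\[
\int v\,dm_s\le s^{-\sigma}\int\psi\,dm_s\le Cs^{1/2-\sigma}t^{1/2+\sigma}.
\]
Let $\Omega$ increase to $M$. By \eqref{GK} and the symmetry of $K$, we obtain, for $t\le s$,
\begin{equation}\label{key}
\iint\left(|\nabla_xG|^\beta+|\nabla_yG|^\beta\right)dm_s(x)\,dm_t(y)\le Cs^{1-\beta}t^\beta(t/s)^\delta.
\end{equation}

\medskip
{\it Step 3. An interpolation inequality.} Let $F$ be a locally Lipschitz function depending on a parameter in a probability space, with expectation $\mathbb E$. Suppose that $s\int_{S_s}|\nabla F|^2\le4$. We claim that
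\begin{equation}\label{int}
\mathbb E\int_{S_s}|\nabla F||\nabla g|\le C\Big((s|S_s|)^{\beta/2}\,\mathbb E\int|\nabla F|^\beta dm_s\Big)^{1/(4-\beta)}.
\end{equation}
Put $R=s|\nabla F|/|\nabla g|$. The left-hand side is $\mathbb E\int R\,dm_s$, and $\int R^2dm_s\le4$. By Jensen's inequality, $\int(s/|\nabla g|)^\beta dm_s\le(s|S_s|)^{\beta/2}$. So, by the Cauchy--Schwarz inequality, $\mathbb E\int R^{\beta/2}dm_s$ is at most the square root of the bracket in \eqref{int}. H\"older's inequality between the exponents $\beta/2$ and $2$ proves the claim.

\medskip
{\it Step 4. Moving the pole.} Fix $t>0$. For $y\in S_t$, distributed according to $m_t$, let
\[
F_y(x)=\min\big(G(x,y)/g(y),1\big).
\]
Then $F_y(o)=1$, and $|\nabla F_y|$ is bounded both by $|\nabla_xG|/t$ and by $|\nabla_x\log G|$. By approximation, \eqref{hardy} applies to $\psi=\min(g/s,1)$. It gives $s\int_{S_s}|\nabla F_y|^2\le4$.

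By \eqref{vol}, $(s|S_s|)^{\beta/2}\le Cs^{\beta-1}$. Therefore \eqref{key} and \eqref{int} yield, for $s\ge t$,
\[
\mathbb E\int_{S_s}|\nabla F_y||\nabla g|\le C(t/s)^{\delta/(4-\beta)}.
\]
Sum this over $s,2s,4s,\dots$ and use \eqref{rad}. We find a constant $L\ge2$ such that, for $s=Lt$,
\begin{equation}\label{half}
\iint F_y(x)\,dm_s(x)\,dm_t(y)\ge\frac12.
\end{equation}

\medskip
{\it Step 5. The lower bound.} Keep $s=Lt$, and exchange the roles of the variables. For $x$ distributed according to $m_s$, let $H_x(y)=\min(G(x,y)/t,2)$. When $y\in S_t$ one has $H_x(y)\ge F_y(x)$, so $\mathbb E\int H_x\,dm_t\ge1/2$ by \eqref{half}. When $y\in S_{t/8}$, the function $G(\cdot,y)$ is harmonic near $\{g\ge s\}$. So $\mathbb EH_x(y)\le g(y)/t\le1/4$ by \eqref{rad}. Subtracting the identities \eqref{rad} at the levels $t$ and $t/8$, we get
\[
\mathbb E\int_{\{t/8<g<2t\}}|\nabla H_x||\nabla g|\ge\frac14.
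\]
Hence $\mathbb E\int_{S_\tau}|\nabla H_x||\nabla g|\ge1/16$ for some $\tau\in\{t/8,t/4,t/2,t\}$.

Now $\int_M|\nabla H_x|^2=2/t$, and $\mathbb E\int|\nabla H_x|^\beta dm_\tau\le Ct^{1-\beta}$ by \eqref{key}. Thus \eqref{int} gives $(t|S_\tau|)^{\beta/2}t^{1-\beta}\ge c$, that is, $|S_\tau|\ge ct^{-n/(n-2)}$.

Put $T=t^{-2/(n-2)}$ and $E=\{g>t/8\}$. We have shown that $\int_Eg\ge cT$, while $|E|\le CT^{n/2}$. On the other hand,
\[
\int_Eg=\int_0^\infty\!\!\int_Ep_\rho(o,\cdot)\,d\rho\le\varepsilon T+\int_{\varepsilon T}^{T/\varepsilon}\!\!\int_Ep_\rho(o,\cdot)\,d\rho+C\varepsilon^{n/2-1}T.
\]
Fix $\varepsilon$ small. Then $\int_Ep_\rho(o,\cdot)\ge c$ for some $\rho\ge\varepsilon T$, and therefore
\[
p_{2\varepsilon T}(o,o)\ge p_{2\rho}(o,o)=\|p_\rho(o,\cdot)\|_2^2\ge c/|E|\ge cT^{-n/2}.
\]
Since $T$ and $o$ are arbitrary, the lower bound is proved.

\medskip
{\it Step 6. Conformal parabolicity.} Write $a=(p-2)/2$. For $p=n$, condition \eqref{a} is exactly $\alpha<\frac4{n-1}$. So it also holds for some $p>n$. For these two exponents we claim that
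\begin{equation}\label{GN}
\|\nabla f\|_p^2\le C\|f\|_\infty\|\Delta f\|_{p/2}
\end{equation}
whenever $f$ is smooth, $|\nabla f|\in L^2$, and the right-hand side is finite.

Put $D=|\nabla f|$ and $Q=|\Hess f|$. Multiply Bochner's formula by $\chi^2D^{p-4}$. Integrate by parts the terms containing $\Delta(D^2)$ and $\nabla f\cdot\nabla\Delta f$. This is legitimate since $D^{p-4}\nabla f$ is locally Lipschitz. Applying (SP$_\alpha$) to $\chi D^a$, we find
\[
\int\chi^2D^{p-4}\big(Q^2-(\alpha a^2-2a+2)|\nabla D|^2\big)\le C\int D^{p-4}(\chi|\Delta f|+D|\nabla\chi|)(\chi Q+D|\nabla\chi|).
\]
Separating the trace of the Hessian gives $|\nabla D|^2\le\frac{n-1}nQ^2+CQ|\Delta f|$. By \eqref{a}, $\alpha a^2-2a+2<\frac n{n-1}$. Hence, by Young's inequality,
\[
\int\chi^2D^{p-4}Q^2\le CJ,\qquad J=\int\chi^2D^{p-4}|\Delta f|^2+\int D^{p-2}|\nabla\chi|^2.
\]
Next,
\[
I:=\int\chi^2D^p=-\int f\operatorname{div}(\chi^2D^{p-2}\nabla f)\le C\|f\|_\infty I^{1/2}J^{1/2}.
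\]
Take $\chi=\xi^a$, where $\xi$ is a cut-off function equal to $1$ on $B(o,R)$, with $|\nabla\xi|\le1/R$. By H\"older's inequality,
\[
I\le C\|f\|_\infty^2\Big(I^{\frac{p-4}p}\|\Delta f\|_{p/2}^2+R^{-2}I^{\frac{p-4}{p-2}}\|D\|_2^{\frac4{p-2}}\Big).
\]
Thus $I$ stays bounded as $R\to\infty$, and \eqref{GN} follows.

Apply \eqref{GN} to $f_t=p_t(o,\cdot)/p_t(o,o)$. By Step 5, (S) and the spectral theorem, $\|f_t\|_\infty\le C$ and $\|\Delta f_t\|_q\le Ct^{\frac n{2q}-1}$ for $2\le q\le\infty$. Hence
\[
\|\nabla f_t\|_p\le Ct^{\frac n{2p}-\frac12}.
\]
With $p>n$ and $f_t(o)=1$, Morrey's inequality on compact sets shows that $f_t\to1$ locally uniformly as $t\to\infty$. With $p=n$, we see that $\nabla f_t$ is bounded in $L^n$, so it tends weakly to $0$. By Mazur's lemma, there are convex combinations $\psi_j$ of the functions $f_t$, $t\ge j$, with $\|\nabla\psi_j\|_n\to0$. The functions $\chi_j=(\psi_j-1/j)_+$ have compact support and the required properties.
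\end{proof}

\end{document}
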